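\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\GG}{\mathbf G}
\newcommand{\KK}{\mathbf K}
\renewcommand{\O}{\mathcal O}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Wh}{\mathcal W}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fz}{\mathfrak z}
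\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\title{Guo--Jacquet periods for $\GL(2n)$ are Bessel periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL(2n)$ over a number field $F$, let $E/F$ be a quadratic extension, and let $\chi$ be an id\`ele class character of $E$. For trivial $\chi$ and under local hypotheses, Feigon, Martin and Whitehouse showed that a nonzero $\GL(n,E)$ period forces $\pi$ to be symplectic with $L(1/2,\pi_E)\ne0$. We prove, with no local hypotheses, that the $\chi$-twisted $\GL(n,E)$ period of a form in $\pi$ equals the Bessel period of a form in the descent of $\pi$ to $\GSpin(2n+1)$. The identity holds for the periods themselves, phases included, and one pair of forms serves for all $(E,\chi)$ with prescribed behaviour at finitely many places.

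We deduce that the $\GL(n,E)$ periods of a cusp form, for varying $E$, are Whittaker coefficients of a single automorphic form on the metaplectic group. This extends Shintani's lifting to every rank.
\end{abstract}

\maketitle

\section{Introduction}

A period of an automorphic form often detects both a functorial lift and the nonvanishing of an $L$-value. One may then ask what the period becomes on the group from which the form is lifted. We answer this for the periods on $\GL_{2n}$ studied by Guo and Jacquet: they become Bessel periods. The tool is a relative trace identity which holds for all test functions and is uniform in the quadratic extension.

\subsection{Background}
Let $E/F$ be a quadratic extension of number fields, $\A$ the ad\`eles of $F$, and $D$ a quaternion algebra over $F$ containing $E$. Guo and Jacquet \cite{Guo} conjectured an extension to $\GL_n(D)\supset\GL_n(E)$ of Waldspurger's theorem on toric periods. The following part of it was proved with a simple relative trace formula.

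\begin{thm}[Feigon--Martin--Whitehouse \cite{FMW}]\label{thm:FMW}
Let $\pi_D$ be a cuspidal representation of $\GL_n(D(\A))$ with trivial central character and cuspidal Jacquet--Langlands transfer $\pi$. Assume that the archimedean places split in $E$, that $\pi_D$ is supercuspidal at a split place, and that it is $\GL_n(E)$-elliptic at a second place. If $\pi_D$ has a nonzero $\GL_n(E)$ period, then $\pi$ is of symplectic type and $L(1/2,\pi_E)\neq0$.
\end{thm}

Pollack, Wan and Zydor \cite{PWZ} removed the local hypotheses for split $D$. Matringe, Offen and Yang \cite{MOY} removed them for all inner forms, and gave necessary and sufficient conditions for the period to be nonzero. Xue and Zhang \cite{XZ} treated periods twisted by a character $\chi$ of $\A_E^\times$, when the archimedean places split, $\pi_E$ is cuspidal, and one local component is elliptic. In \cite{FMW} it is also suggested that the square of the absolute value of the period should be given by a formula involving the $L$-value.

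These statements concern one pair $(E,\chi)$ at a time, and even a formula for the absolute value leaves a phase undetermined for each pair. For $n=1$ more is known. By the work of Shintani \cite{Shi} and Katok--Sarnak \cite{KS}, the toric periods for all $E$, with their signs, are Fourier coefficients of one form of half-integral weight. For $n=2$ the theta correspondence turns $\GL_2(E)$ periods into Bessel periods on $\GSp_4$; see \cite{PTB}. Furusawa and Martin \cite{FM} discuss the relation to be expected, for general $n$, between the nonvanishing of the two kinds of period.

\subsection{Main results}
Fix a nontrivial character $\psi$ of $F\bs\A$ and a unitary id\`ele class character $\omega$ of $F$. Let $d\in F^\times$ be a nonsquare, let $E=F(\sqrt d)$, and let $\chi$ be a unitary character of $E^\times\bs\A_E^\times$ whose restriction to $\A^\times$ is $\omega$. The letter $Z$ denotes the central $\GL_1$ of the group at hand.

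Let $L$ be a space with basis $w_1,\dots,w_n,e_1,\dots,e_n$ and put $G=\GL(L)$. Let $\sqrt d$ act on $L$ by
\[ J_de_i=w_i,\qquad J_dw_i=de_i, \]
and let $H=H_d\cong\GL_n(E)$ be its centralizer. For a cusp form $\phi$ with central character $\omega^n$, put
\[ \Pc_{d,\chi}(\phi)=\int_{Z(\A)H(F)\bs H(\A)}\phi(h)\,\chi({\det}_Eh)^{-1}\,dh. \]

Let $W$ be the quadratic space with basis $w_1,\dots,w_n,w_0,w_n^*,\dots,w_1^*$, whose nonzero inner products are $(w_i,w_i^*)=1$ and $(w_0,w_0)=-2$. Put $G'=\GSpin(W)$, using the Clifford relation $x^2=\frac12(x,x)$. Set $y_i=w_i$ for $i<n$ and $y_n=w_n-dw_n^*$. The Bessel subgroup is
\[ R=R_d=\Big\{r\in G':\ ry_j=y_j+\sum_{i<j}r_{ij}y_i\ \text{ for some scalars } r_{ij}\ \ (1\le j\le n)\Big\}. \]
It is the semidirect product of its unipotent radical $R^u$ and $T=\GSpin\langle w_0,w_n+dw_n^*\rangle$. We identify $T$ with $E^\times$ by $\sqrt d=w_0(w_n+dw_n^*)$. For $r\in R$ with component $z\in T$ put $\nu(r)=\chi(z)\psi(-\sum_i r_{i,i+1})$. The Bessel period is
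\[ \Bc_{d,\chi}(\phi')=\int_{Z(\A)R(F)\bs R(\A)}\phi'(r)\,\nu(r)^{-1}\,dr. \]

Let $\pi$ be a cuspidal representation of $G(\A)$ with central character $\omega^n$; we work with smooth vectors. Consider the sum of the cuspidal representations of $G'(\A)$ with central character $\omega$ whose Satake parameters map to those of $\pi$ at almost all places. The \emph{descent} $\sigma$ of $\pi$ is the orthogonal complement, in this space, of the forms with zero Whittaker function. By \cite{AS2,HS}, $\sigma\ne0$ exactly when the partial $L$-function $L^S(s,\pi,\Lambda^2\otimes\omega^{-1})$ has a pole at $s=1$. If in addition $\omega=1$, then $\sigma$ is an irreducible generic representation of $\SO_{2n+1}(\A)$ \cite{GRS,JS}.

Now let $(d,\chi)$ vary. Fix a finite set $S$ of places containing the archimedean and even places and those where $\psi$ or $\omega$ is ramified. Fix $d_0\in F_S^\times$ and a unitary character $\chi_0$ of $F_S[\sqrt{d_0}]^\times$ extending $\omega_S$. We call $(d,\chi,t)$, with $t\in F_S^\times$, \emph{admissible} if
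\begin{enumerate}
\item[(a)] $d=t^2d_0$ in $F_S$, and $\chi_S=\chi_0$ under the identification $\sqrt d=t\sqrt{d_0}$;
\item[(b)] for $v\notin S$, the ring $\O_v[\sqrt d]$ is the largest order of $E_v$ on whose units $\chi_v$ is trivial.
\end{enumerate}
Thus $E$ and $\chi$ may ramify arbitrarily outside $S$. If $S$ generates the class group of $F$, then (b) can always be arranged by multiplying $d$ by a square.

The group $\GL\langle w_1,\dots,w_n\rangle$ lies in both $G$ and $G'$ (see Section \ref{sec:notation}). Let $m_t$ be its scalar element $t^{-1}$, at the places in $S$. Over $F_S$ it conjugates $H_{d_0}$ to $H_d$ and $R_{d_0}$ to $R_d$. We fix Haar measures on $H_{d_0}(F_S)$ and $R_{d_0}(F_S)$ and transport them by $m_t$. For $v\notin S$ we give volume one to the intersections of $H_d(F_v)$ and $R_d(F_v)$ with $K_v=G(\O_v)$ and $K_v'=G'(\O_v)$ respectively. Put $K^S=\prod_{v\notin S}K_v$, and define $K'^S$ likewise.

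\begin{thm}\label{thm:main}
Suppose $\pi$ is unramified outside $S$. For every $K^S$-fixed $\phi\in\pi$ there is a $K'^S$-fixed $\phi'\in\sigma$ such that
\begin{equation}\label{eq:main}
\Pc_{d,\chi}\big(\pi(m_t)\phi\big)=\Bc_{d,\chi}\big(\sigma(m_t)\phi'\big)\qquad\text{for all admissible }(d,\chi,t).
\end{equation}
Conversely, for every $K'^S$-fixed $\phi'\in\sigma$ there is a $K^S$-fixed $\phi\in\pi$ satisfying \eqref{eq:main}.
\end{thm}

This follows from Theorem \ref{thm:test}, in which $\phi$ and $\phi'$ are related by a local transfer that does not depend on $\pi$. Specializing to one pair $(E,\chi)$ gives the following form of Theorem \ref{thm:FMW} for split $D$.

\begin{cor}\label{cor:nonvan}
For any $E$ and $\chi$, the period $\Pc_{d,\chi}$ is nonzero on $\pi$ if and only if $L^S(s,\pi,\Lambda^2\otimes\omega^{-1})$ has a pole at $s=1$ and $\Bc_{d,\chi}$ is nonzero on $\sigma$. When $\omega=1$, these conditions imply $L(1/2,\pi_E\otimes\chi^{-1})\ne0$.
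\end{cor}

The next result uses the uniformity in $E$. Let $\Wh_d$ be the Whittaker coefficient on the metaplectic group $\Mp_{2n}$ whose character has parameter $d$ on the long simple root. Let $\tilde m_t$ be a lift of the scalar $t^{-1}$ in the Siegel Levi subgroup, and $\epsilon(t)$ the corresponding Weil index. The normalizations are in Section \ref{sec:shintani}.

\begin{thm}\label{thm:shintani}
Let $\omega=1$, and let $\Delta$ be a set of representatives for $F_S^\times/F_S^{\times2}$. For every $K^S$-fixed $\phi\in\pi$ there is an automorphic form $\tilde\phi$ on $\Mp_{2n}(\A)$, in the theta lift of $\sigma$, such that
\[ \Wh_d(\tilde m_t\tilde\phi)=\epsilon(t)\,|t|_S^{-n(2n+1)/2}\;\Pc_{d,1}\big(\pi(m_t)\phi\big) \]
for every nonsquare $d\in F^\times$ with $\ord_vd\in\{0,1\}$ for all $v\notin S$. Here $d=t^2d_0$ with $d_0\in\Delta$.
\end{thm}

\subsection{Outline of method}
To test functions $f_H$ on $H\bs G$ and $f_R$ on $R\bs G'$ we attach theta series by summing over rational points. We prove the equality of Whittaker coefficients
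\begin{equation}\label{eq:intro-rti}
\Wh(\theta_{f_H})=\Wh'(\theta_{f_R})
\end{equation}
for matching functions. Both sides come from the symmetric space of $\GSpin_{4n}$ attached to $\mathrm U(n,n)$. The left side is obtained from a constant term, and the right side from the Fourier coefficient used in automorphic descent (Section \ref{sec:orbits}).

In Section \ref{sec:local} we connect the two by exchanging root subgroups. This gives matching functions in both directions at every place. It also gives the fundamental lemma for the whole Hecke algebra at every $v\notin S$, including those where $E$ or $\chi$ ramifies. In Section \ref{sec:rti} we extract the contribution of $\pi$ from \eqref{eq:intro-rti} as the residue of a Rankin--Selberg series of Hecke operators. No cuspidality or ellipticity of the test functions is needed.

\subsection{Further remarks}
The idea of proving a trace identity through automorphic descent is due to Mao and Rallis \cite{MR}, who related $\GL_n\times\GL_n$ periods to $\Mp_{2n}$ by way of $\Sp_{4n}$. Valverde \cite{Va} studied the analogous identity for untwisted $\GL_n(E)$ periods, with a view to generalizing Kohnen's formula. These are the closest antecedents of Theorem \ref{thm:shintani}. Passing through $\GSpin_{4n}$ instead is what lets us include $\chi$. Root exchange is due to Ginzburg, Rallis and Soudry \cite{GRS}, and we organize it by varying a grading, as in \cite{GGS}.

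Our method needs Whittaker coefficients on $G$, and we do not prove an identity like \eqref{eq:main} for nonsplit $D$. In that case one should expect nongeneric members of the packet of $\sigma$ to occur.

\section{Notation}\label{sec:notation}

In local statements $k$ is a completion of $F$ or the product $F_S$, we have $d\in k^\times$, and $E=k[\sqrt d]$ may be split. We then identify groups with their $k$-points. Groups act on functions by right translation, and $\alpha*f=\int\alpha(g)\,gf\,dg$. We write $[N]=N(F)\bs N(\A)$. Measures on unipotent groups come from integral bases and the self-dual measures for $\psi$.

Let $V=L\oplus L^*$ be the hyperbolic space of $L$, with dual basis vectors $w_i^*,e_i^*$. We identify $a\wedge b$ with the map $x\mapsto(b,x)a-(a,x)b$. Then $\so(V)=\bigwedge^2V$, and
\begin{equation}\label{eq:trace}
\tfrac12\tr\big(\xi\circ(a\wedge b)\big)=(\xi a,b)\qquad(\xi\in\so(V)).
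\end{equation}
Embed $W$ in $V$ by $w_0=e_n-e_n^*$. Put
\begin{gather*}
\eps_i=e_i\quad(i<n),\qquad \eps_n=e_n+e_n^*,\\
A=\langle e_1,\dots,e_{n-1}\rangle,\qquad A'=\langle w_1,\dots,w_{n-1}\rangle,\qquad V_4=\langle e_n,w_n,e_n^*,w_n^*\rangle.
\end{gather*}
Let $\GG=\GSpin(V)$. It contains $G'$. It also contains $G$, acting in the natural way on the spin module $\bigwedge^\bullet L$. The intersection $G\cap G'$ contains $\GL\langle w_1,\dots,w_n\rangle$. Let $\tau_a$ be the element of this last group which multiplies $w_1$ by $a$ and fixes the other $w_i$.

Extend $J_d$ to an element of $\so(V)$ preserving $L^*$. Then $J_d^2=d$ and $J_d\eps_i=y_i$. Let $U$ be the centralizer of $J_d$ in $\GG$. Its image in $\SO(V)$ is a unitary group. The map $g\mapsto g^{-1}J_dg$ identifies $U\bs\GG$ with a closed conjugacy class $X\subset\so(V)$. The $\sqrt d$-eigenspace of $J_d$ has pure spinor $\bigwedge_i(w_i+\sqrt d\,e_i)$, on which $U$ acts through a homomorphism $z:U\to E^\times$. On $H$ this is $\det_E$. On $T\subset U$ it is the identification above, because $w_0(w_n+dw_n^*)$ multiplies $w_n+\sqrt d\,e_n$ by $\sqrt d$.

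Let $\Sc$, $\Sc_H$, $\Sc_R$ be the Schwartz spaces of functions on $\GG$, $G$, $G'$ which transform on the left by $(U,\chi\circ z)$, $(H,\chi\circ\det_E)$, $(R,\nu)$. They are the images of the Schwartz spaces of the groups under averaging over the subgroup. Equivalently, their elements are smooth and have compact support modulo the subgroup (at finite places), or have all right derivatives rapidly decreasing modulo the subgroup (at infinite places). By Dixmier--Malliavin \cite{DM}, each element is a finite sum of terms $\alpha*f$, with $\alpha$ a compactly supported test function on any prescribed closed algebraic subgroup.

For $v\notin S$ we always assume condition (b), and we put $\KK=\GG(\O_v)$. One coordinate of the pure spinor equals $1$, so $z(U\cap\KK)\subset\O_v[\sqrt d]^\times$. Hence there is a unique $\KK$-invariant $f^0\in\Sc$ supported on $U\KK$ with $f^0(1)=1$. Define $f_H^0$ and $f_R^0$ likewise. The global spaces are restricted tensor products with respect to these functions. For global $f\in\Sc$ put
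\[ \theta_f(g)=\sum_{\delta\in U(F)\bs\GG(F)}f(\delta g), \]
and similarly for $\Sc_H$ and $\Sc_R$. These series converge absolutely and have uniform moderate growth. Since $[R]$ is compact modulo the center, $\theta_{f_R}$ and its derivatives are bounded.

Let $N\subset G$ be the upper unitriangular group for the basis $w_1,\dots,w_n,e_1,\dots,e_n$, with its standard generic character. Let $N'\subset G'$ be the maximal unipotent subgroup for the flag $w_1,\dots,w_n$. Put $w_{n+1}^*=w_0$, and give $N'$ the character with coefficient one on each $w_i\wedge w_{i+1}^*$. The associated global Whittaker coefficients are $\Wh$ and $\Wh'$.

For $v\notin S$ let $\Hc$ be the spherical Hecke algebra of $G$. Let $h\mapsto h'$ be the homomorphism to that of $G'$ which is dual to $\GSp_{2n}(\C)\subset\GL_{2n}(\C)$. For a vector $f$ in a smooth representation of $G$ or $G'$, let $[f]$ be its image in the Whittaker coinvariants. If $f$ is spherical and $\lambda$ is dominant, then
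\begin{equation}\label{eq:CS}
[\varpi^\lambda f]=\delta_B^{1/2}(\varpi^\lambda)\,[h_\lambda f],
\end{equation}
where $\delta_B$ is the modulus character of the Borel subgroup and the Satake transform of $h_\lambda$ is the character of highest weight $\lambda$. For the universal module $C_c^\infty(G/K)$ this follows from the Casselman--Shalika formula \cite{CS} by pairing with spherical Whittaker functions, and the general case follows from that one.

\section{Relevant orbits}\label{sec:orbits}

In this section we work over any field of characteristic zero. A \emph{datum} $(\fn,\ell)$ is the Lie algebra of a unipotent subgroup of $\GG$ together with a linear form vanishing on $[\fn,\fn]$. It defines the character $\psi_\ell(u)=\psi(\ell(\log u))$. We call $J\in X$ \emph{relevant} if $\ell$ vanishes on the centralizer of $J$ in $\fn$. All our orbit computations rest on the following lemma.

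\begin{lem}\label{lem:cyclic}
If $J$ is relevant, there is $\xi\in\so(V)$ with $\xi J=-J\xi$ and $\ell(u)=\frac12\tr(\xi u)$ for $u\in\fn$. Every $\xi$-cyclic subspace of $V$ is isotropic for the symplectic form $(Ja,b)$, and so has dimension at most $2n$.
\end{lem}

\begin{proof}
Extend $\ell$ to a linear form on $\so(V)$ vanishing on the centralizer of $J$, and represent it by $\xi$. The orthogonal complement of the centralizer consists of the elements anticommuting with $J$. Hence $(J\xi a,b)=(Ja,\xi b)$. It follows that
\[ (J\xi^ia,\xi^ja)=(J\xi^{i+j}a,a)=(Ja,\xi^{i+j}a), \]
and the last two terms are negatives of each other.
\end{proof}

\subsection{Relevant orbits for $G$}
Let $P=ZGN_P\subset\GG$ be the stabilizer of $L$, so that $\fn_P=\bigwedge^2L$. A superscript $U$ denotes intersection with $U$. We have $\fn_P=\fn_P^U\oplus\fr$, where
\begin{equation}\label{eq:nP}
\fn_P^U=\langle e_i\wedge w_j+e_j\wedge w_i,\ \ w_i\wedge w_j-d\,e_i\wedge e_j\rangle,\qquad
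\fr=\langle e_i\wedge e_j,\ e_i\wedge w_j:\ i<j\rangle .
\end{equation}
This follows from $[J_d,a\wedge b]=J_da\wedge b+a\wedge J_db$. On $\fr$ that formula reads
\begin{equation}\label{eq:adJ}
[J_d,e_i\wedge e_j]=w_i\wedge e_j+e_i\wedge w_j,\qquad [J_d,e_i\wedge w_j]=w_i\wedge w_j+d\,e_i\wedge e_j.
\end{equation}

Let $x_1,\dots,x_{2n},x_1^*,\dots,x_{2n}^*$ be a hyperbolic basis of $V$, and put $L'=\langle x_1,\dots,x_{2n}\rangle$. Its \emph{Borel datum} is the span of the $x_i\wedge x_j$ and $x_i\wedge x_j^*$ with $i<j$, where $\ell$ is $1$ on each $x_i\wedge x_{i+1}^*$ and $0$ on the other basis vectors. For the standard basis of $L$ this is the group $N_PN$, with the character of $N$ extended trivially to $N_P$.

\begin{lem}\label{lem:orbG}
If $J\in X$ is relevant for the Borel datum, then $JL'=L'$ and $\tr(J|_{L'})=0$, and $L'$ lies in the $\SO(V)$-orbit of $L$. The $J\in X$ with $JL=L$ and $\tr(J|_L)=0$ form the $P$-orbit of $J_d$, and $U\cap P=ZHN_P^U$.
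\end{lem}

\begin{proof}
Put $x_{2n+1}=0$. If $a$ is orthogonal to $x_1,\dots,x_i$, then $x_i\wedge a\in\fn$ and $\ell(x_i\wedge a)=(x_{i+1},a)$. By \eqref{eq:trace}, the element $\xi$ of Lemma \ref{lem:cyclic} satisfies $\xi x_i\in x_{i+1}+\langle x_1,\dots,x_i\rangle$. So $L'$ is cyclic, and therefore $JL'\subset L'^\perp=L'$.

Over the algebraic closure, $\xi$ interchanges the two eigenspaces of $J$ on $L'$, and its kernel on $L'$ has dimension at most one. So both eigenspaces have dimension $n$. Thus $L'$ meets the $\sqrt d$-eigenspace of $J$ in dimension $n$, just as $L$ meets that of $J_d$. The parity of this dimension determines the $\SO(V)$-orbit of a maximal isotropic subspace, so $L'$ is in the orbit of $L$.

If $JL=L$ with trace zero, we may conjugate by $G$ to get $J=J_d+b$ with $b\in\fn_P$. The equation $J^2=d$ says that $b$ anticommutes with $J_d$. Then $b=[J_d,b']$ with $b'=J_db/2d\in\fn_P$, so $J$ is $N_P$-conjugate to $J_d$. The assertion on $U\cap P$ is clear.
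\end{proof}

\subsection{Relevant orbits for $G'$}
Let $N_Q$ be the unipotent radical of the stabilizer of the flag $e_1,\dots,e_{n-1}$. Its Lie algebra is spanned by the $e_i\wedge a$ with $i<n$ and $a$ orthogonal to $e_1,\dots,e_i$. Put $\ell_Q(u)=\sum_{i<n}(u\eps_{i+1},e_i^*)$, so that $\ell_Q(e_i\wedge a)=(\eps_{i+1},a)$. The group $G'$ preserves this datum.

\begin{lem}\label{lem:orbG'}
\begin{enumerate}
\item If $d$ is not a square, every $J$ relevant for $(\fn_Q,\ell_Q)$ lies in the $N_QG'$-orbit of $J_d$.
\item The space $\fn_Q^U$ is spanned by the $e_i\wedge w_j+e_j\wedge w_i$ with $i,j<n$.
\item The projection of $U\cap N_QG'$ to $G'$ is $R$. If $ur\in U$ with $u\in N_Q$ and $r\in G'$, then $\ell_Q(\log u)=\sum_i r_{i,i+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As before, $\xi e_i\in\eps_{i+1}+\langle e_1,\dots,e_i\rangle$ for $i<n$. So all $\eps_i$ lie in the cyclic subspace of $e_1$, and $(J\eps_i,\eps_j)=0$. View $V$ as a Hermitian space over $E$ by means of $J$.

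Suppose that $e_j$, with $j<n$, lies in the $E$-span of $e_1,\dots,e_{j-1}$. Since $\xi$ is conjugate-linear, this span is $\xi$-stable, and so it contains $\eps_n$. That is impossible, because the span is totally isotropic and $(\eps_n,\eps_n)=2$. Hence $\eps_1,\dots,\eps_n$ are independent over $E$, with the same Hermitian Gram matrix as for $J_d$. By Witt's theorem, $J=g^{-1}J_dg$ for some $g\in\GG$ fixing every $\eps_i$. Such a $g$ lies in $N_QG'$.

(2) An element $u\in\fn_Q^U$ maps the $J_d$-stable space $A\oplus A'\oplus V_4$ into $A$, hence into $A\cap J_dA=0$. So $u\in A\wedge(A\oplus A')\subset\fn_P$, and we apply \eqref{eq:nP}.

(3) If $ur\in U$, then $ur\eps_j=u\eps_j=\eps_j+\sum_{i<j}u_{ij}\eps_i$. Applying $J_d$ gives $ury_j=y_j+\sum_{i<j} u_{ij}y_i$. Since $ury_j\equiv ry_j$ modulo $A$ and both vectors lie in $W$, we get $r\in R$ and $r_{ij}=u_{ij}$. Conversely $T\subset U$, and the Lie algebra of $R^u$ is spanned by the $w_i\wedge a$ with $i<n$ and $a\in W$ orthogonal to $w_1,\dots,w_i$. For these, $e_i\wedge J_da\in\fn_Q$, and $w_i\wedge a-e_i\wedge J_da$ commutes with $J_d$.
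\end{proof}

\section{Local matching}\label{sec:local}

\subsection{Two integral transforms}
For $f\in\Sc$ define functions on $G$ and $G'$ by
\[ \sC f(g)=|\det g|^{1-n}\int_{N_P^U\bs N_P}f(ug)\,du,\qquad
\sD f(g)=\int_{N_Q^U\bs N_Q}f(ug)\,\psi_{\ell_Q}(u)^{-1}\,du . \]
The first measure comes from the basis of $\fr$ in \eqref{eq:nP}. The second comes from a $\Z$-basis of $\fn_Q/\fn_Q^U$, which does not depend on $d$.

\begin{lem}\label{lem:surj}
These formulas define surjections $\sC:\Sc\to\Sc_H$ and $\sD:\Sc\to\Sc_R$.
\end{lem}

\begin{proof}
We write the argument for a single place. Unipotent orbits in $X$ are closed, so the integrals converge and are bounded by a power of the norm of $g$ which does not depend on $f$.

The group $H$ acts on $\fn_P/\fn_P^U\cong\bigwedge_E^2L$ with determinant $(\det h)^{n-1}$. This gives the equivariance of $\sC f$. That of $\sD f$ follows from Lemma \ref{lem:orbG'}(3), since $T$ acts with determinant one on $\fn_Q$ and trivially on $\fn_Q^U$.

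Write $J=(ug)^{-1}J_d(ug)$. In the first integral $J|_L=g^{-1}J_dg|_L$, so $\sC f$ and its derivatives decrease rapidly.

For the second, use the Iwasawa decomposition $g=rag_3\kappa$. Here $r\in R^u$, $a=\mathrm{diag}(a_i)\in\GL(A')$, $g_3\in\GSpin\langle w_n,w_0,w_n^*\rangle$, and $\kappa$ lies in a maximal compact subgroup. Put
\[ \beta_j=|a_j|^{-1}\quad(j<n),\qquad\beta_n=\|g_3^{-1}y_n\|. \]
The size of $g$ modulo $R$ is measured by $\beta=\max_j\beta_j^{\pm1}$. Moreover $\beta_n$ is bounded below, because $(y_n,y_n)=-2d$. We have
\begin{equation}\label{eq:Jeps}
J\eps_j\equiv g^{-1}\Big(y_j+\sum_{i<j}u_{ij}y_i\Big)\pmod A,
\end{equation}
so $\beta_j\ll\|J\|$. Therefore $\sD f(g)\ll(\max_j\beta_j)^{-M}\beta^B$ for every $M$, with $B$ independent of $M$ and $f$.

Next let $x$ be $w_j\wedge w_{j+1}^*$ if $j<n-1$, and a suitable unit vector in $w_{n-1}\wedge\langle w_n,w_0,w_n^*\rangle$ if $j=n-1$. Equivariance gives
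\begin{equation}\label{eq:support}
\sD f\big(rag_3\exp(sx)\kappa\big)=\psi(s\lambda)\,\sD f(g),\qquad |\lambda|\asymp\beta_{j+1}/\beta_j .
\end{equation}
At a finite place this bounds $\beta_{j+1}/\beta_j$ on the support. At an infinite place, differentiating in $s$ gains any power of $\beta_j/\beta_{j+1}$. Since $\beta_n$ is bounded below, $\sD f\in\Sc_R$ in both cases.

The $P$-orbit and the $N_QG'$-orbit of $J_d$ are locally closed submanifolds of $X$, fibred over $H\bs G$ and $R\bs G'$. Hence the images of $\sC$ and $\sD$ contain all functions of compact support modulo the subgroup. The images are also stable under convolution by Schwartz functions on $G$ and $G'$. By \cite{DM} they are the whole spaces.
\end{proof}

For the unit elements we need a well-known description of lattices.

\begin{lem}\label{lem:lattice}
At a finite place, every $\O$-lattice in $L$ is $H$-equivalent to $\bigoplus_i\O_ie_i$ for some orders $\O_i\subset E$.
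\end{lem}

\begin{proof}
A lattice $\Lc$ contains an $\O_E$-basis of $\O_E\Lc$. If $E$ is a field this is Nakayama's lemma. If $E$ is split, use in addition that a subspace of $\mathbf F_q^n\oplus\mathbf F_q^n$ which maps onto both factors contains the graph of an isomorphism. So we may assume $\O^n\subset\Lc\subset\O_E^n$. If $\O_E=\O[\lambda]$, then $\Lc=\O^n\oplus\lambda\Lc'$ with $\Lc'\subset\O^n$. Apply the elementary divisor theorem to $\Lc'$.
\end{proof}

\begin{lem}\label{lem:unit}
For $v\notin S$ we have $\sC f^0=f_H^0$ and $\sD f^0=f_R^0$.
\end{lem}

\begin{proof}
If $\sC f^0(g)\ne0$, then $J_d$ preserves $gL(\O)$. So the orders attached to this lattice by Lemma \ref{lem:lattice} contain $\O[\sqrt d]$. Equivariance forces $\chi$ to be trivial on their units. By (b) they all equal $\O[\sqrt d]$, and hence $g\in HK$. For $u=\exp b$ with $b\in\fr$ we have $u^{-1}J_du=J_d+[J_d,b]$. By \eqref{eq:adJ} this is integral exactly when $b$ is. So $\sC f^0(1)=1$.

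Suppose $\sD f^0(g)\ne0$. Then \eqref{eq:Jeps} and \eqref{eq:support} give $1\ge\beta_1\ge\dots\ge\beta_n$. Identify $\GSpin\langle w_n,w_0,w_n^*\rangle$ with $\GL_2$, and $y_n$ with a primitive traceless matrix of square $d$. Since $\beta_n\le1$, the order of the lattice $g_3\O^2$ contains $\O[\sqrt d]$. As above it equals $\O[\sqrt d]$. So $g_3\in T\GL_2(\O)$ and $\beta_n=1$. Then all $\beta_j=1$, and $g\in RK'$.

To see that $\sD f^0(1)=1$, let $u\in N_Q$ be such that $\Lc=uV(\O)$ is $J_d$-stable. We must show $u\in N_Q^UN_Q(\O)$. Vectors in $\Lc\cap A^\perp$ are integral modulo $A$. For integral $x\in A\oplus V_4$, the vector
\[ J_dux=J_dx+J_d(ux-x) \]
lies in $\Lc\cap A^\perp$, and its second term lies in $A'$. So $ux$ is integral. In particular $\Lc\cap A=A(\O)$. For $i<n$ it follows that $w_i\in\Lc$, and then $uw_i-w_i\in A(\O)$. Thus $u$ is integral on $A\oplus A'\oplus V_4$. After multiplying on the right by an element of $N_Q(\O)$, we may assume it is trivial there. Then $\log u\in A\wedge(A\oplus A')$, and \eqref{eq:adJ} finishes the proof.
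\end{proof}

\subsection{Exchange of roots}
Let $\Fc_{\fn,\ell}$ denote the global Fourier coefficient attached to a datum. We call a datum \emph{negligible} if $\Fc_{\fn,\ell}(\theta_f)=0$ for all $f$ (in the global setting), or if the coinvariants $\Sc_{\fn,\ell}$ vanish (at a finite place). A datum with no relevant points is negligible. Globally this follows by unfolding, and locally from \cite[\S6]{BZ}. We treat the two settings together.

A \emph{step} from $(\fn,\ell)$ is a Lie algebra $\fc\oplus\fa\oplus\fb\oplus\fz$ of nilpotent elements, with $\fn=\fc\oplus\fa$ and $\dim\fz\le1$, such that:
\begin{itemize}
\item $\fa$ and $\fb\oplus\fz$ are abelian, and $\fc$ is an ideal containing $[\fa,\fb\oplus\fz]$;
\item $\ell$ vanishes on $\fa$, on $[\fa,\fz]$, and on the bracket of $\fc$ with the whole algebra;
\item $\ell([\cdot,\cdot])$ is a perfect pairing between $\fa$ and $\fb$.
\end{itemize}
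Put $\fn^+=\fc\oplus\fb\oplus\fz$. For $c\in\fz^*$ let $\ell_c$ be $\ell$ on $\fc$, zero on $\fa\oplus\fb$, and $c$ on $\fz$. For a Schwartz function $\alpha$ on $\fa$ put $\hat\alpha(b)=\int_\fa\alpha(a)\psi(\ell([b,a]))\,da$.

\begin{lem}\label{lem:exchange}
Suppose $(\fn^+,\ell_c)$ is negligible for all $c\ne c_0$. Then globally
\[ \Fc_{\fn,\ell}(\hat\alpha*\theta_f)=\Fc_{\fn^+,\ell_{c_0}}(\alpha*\theta_f). \]
At a finite place, sending the class of $\hat\alpha*f$ to that of $\alpha*f$ defines an isomorphism $\Sc_{\fn,\ell}\cong\Sc_{\fn^+,\ell_{c_0}}$. In particular, one of these two data is negligible if and only if the other is.
\end{lem}

\begin{proof}
This is the usual root exchange \cite{GRS}. Fix $c$, and let $\Fc_0,\Fc_1,\Fc_2$ be the coefficients for $\ell_c$ on $\fc+\fz$, $\fc+\fz+\fa$ and $\fn^+$. Fourier expansion along $\fa$ gives $\Fc_0(\theta)=\sum_{b\in\fb(F)}\Fc_1(b\theta)$. Hence $\Fc_2(\theta)=\int_{\fb(\A)}\Fc_1(b\theta)\,db$. Since $\Fc_1(ba\theta)=\psi(\ell([b,a]))\Fc_1(b\theta)$, we obtain $\Fc_2(\alpha*\theta)=\Fc_1(\hat\alpha*\theta)$. By \cite{DM}, the datum $(\fc+\fz+\fa,\ell_c)$ is therefore negligible for $c\ne c_0$. Now expand $\Fc_{\fn,\ell}$ along $\fz$; only the term $c_0$ survives.

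Locally, $\Sc_{\fc+\fz,\ell_c}$ is a smooth representation of the Heisenberg group of $\fa\oplus\fb$, hence a multiple of $C_c^\infty(\fb)$. In this model the coinvariant maps for $\fa$ and $\fb$ are evaluation at $0$ and integration, and the same identity holds. Finally, a smooth $\fz$-module whose coinvariants vanish for all characters but one is isotypic for that character.
\end{proof}

\begin{prop}\label{prop:chain}
There is a chain of steps, independent of $d$ and $\chi$, each satisfying the hypothesis of Lemma \ref{lem:exchange}, which leads from the datum of $N_QN'$ to the conjugate by some $g_0\in\GG(\Z[\frac12])$ of the datum of $N_PN$. The element $g_0$ commutes with every $\tau_a$.
\end{prop}

\begin{proof}
\emph{First part of the chain.} Let $Y=\langle e_1,\dots,e_{n-1},w_1,\dots,w_n\rangle$. Consider the elements $a\wedge b^*$, where $a$ is one of these basis vectors and $b^*$ is one of $e_1^*,\dots,e_n^*,w_1^*,\dots,w_{n+1}^*$. Modulo the ideal $\bigwedge^2Y$ they have the commutation relations of matrix units. For $1-n\le p\le1$ let $\fm_p$ be spanned by $\bigwedge^2Y$ and the following elements of this kind:
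\[ e_i\wedge e_j^*,\ w_i\wedge w_j^*\ \ (i<j),\qquad e_i\wedge w_j^*\ \ (j-i>p),\qquad w_j\wedge e_i^*\ \ (j-i<p). \]
Let $\ell$ be $1$ on the $e_i\wedge e_{i+1}^*$ and $w_i\wedge w_{i+1}^*$, and $0$ on the other basis vectors. Then $(\fm_{1-n},\ell)$ is the datum of $N_QN'$.

To pass from $\fm_{p-1}$ to $\fm_p$, let $\fc$ be their intersection, and put
\[ a_j=e_{j-p}\wedge w_j^*,\qquad b_j=w_j\wedge e_{j-p+1}^*. \]
Give the three types of element above the degrees $j-i$, $j-i-p+\frac12$ and $i-j+p-\frac12$. Then the $a_j$ and $b_j$ span the part of degree $\frac12$, the algebra $\fc/\bigwedge^2Y$ is the part of degree at least $1$, and $\ell$ is supported in degree $1$. Also
\[ \ell([a_j,b_i])=\delta_{j,i}-\delta_{j,i+1}. \]
So we obtain steps as follows. For $p\le0$, let $\fa$ and $\fb$ be spanned by the $a_j$ and $b_j$ with $1\le j\le n-1+p$, and let $\fz=0$. For $p=1$, take $2\le j\le n$, and let $\fz$ be spanned by $b_1+\dots+b_n$. In this last step we identify $c$ with $\ell_c(b_1)$.

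The algebra $\fm_1$ is the positive part of $\so(V)$ for the grading with $\deg w_i=n+1-i$ and $\deg e_i=n-i$ $(1\le i\le n)$. Put $w_{n+1}=e_n^*$. By \eqref{eq:trace}, $\ell_c$ is represented by the element $\xi_c$ of degree $-1$ with
\[ \xi_ce_i=\eps_{i+1}\ \ (i<n),\qquad\xi_cw_1=w_2+c\eps_1,\qquad\xi_cw_i=w_{i+1}\ \ (2\le i\le n). \]
Thus $\xi_c^nw_1=ce_n+(1+c)e_n^*$. Any other representative $\xi$ differs from $\xi_c$ by terms of degree at least $0$. Hence $(\xi^jw_1,w_1)$ is zero for $j<2n$ and equals $\pm2c(1+c)$ for $j=2n$. By Lemma \ref{lem:cyclic}, $(\fm_1,\ell_c)$ is negligible unless $c\in\{0,-1\}$.

For these two values put $x_1=w_1$ and
\[ x_{i+1}=w_{i+1}+c\eps_i,\qquad x_{2n+1-i}^*=(-1)^{n+1-i}\big(w_{i+1}-(1+c)\eps_i\big)\qquad(1\le i\le n). \]
These vectors form a $\Z$-basis of the part of $V$ of degree at least $0$. Complete it by duality to a homogeneous hyperbolic basis. Then $\deg x_i=n+1-i$, and
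\begin{equation}\label{eq:xi}
\xi_cx_i=x_{i+1},\qquad\xi_cx_i^*=-x_{i-1}^*\qquad(x_{2n+1}=x_0^*=0).
\end{equation}
The isometry carrying the basis for $c=0$ to that for $c=-1$ preserves the grading and interchanges the two isotropic lines of degree $0$. So it has determinant $-1$. Hence there is exactly one value $c_0$ for which $L'=\langle x_i\rangle$ lies in the $\SO(V)$-orbit of $L$.

\emph{Second part of the chain.} Fix $c\in\{0,-1\}$, write $\xi^\circ=\xi_c$, and let $\ell$ now be the form represented by $\xi^\circ$. Let $\fn_m$ be spanned by
\[ x_i\wedge x_j^*\ \ (i<j),\qquad x_i\wedge x_j\ \ (i+j\le m),\qquad x_i^*\wedge x_j^*\ \ (i+j\ge m+2). \]
Then $\fn_{2n+1}=\fm_1$, and $(\fn_{4n-1},\ell)$ is the Borel datum of the basis $x_i$.

Let $2n+2\le m\le4n-1$. Give $x_i$ the weight $i$ and $x_j^*$ the weight $m+\frac12-j$. The elements lowering weights by at least $1$ form $\fc=\fn_{m-1}\cap\fn_m$. Those lowering weights by $\frac12$ form $\fa\oplus\fb\oplus\fz$, where
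\[ \fa=\langle x_i^*\wedge x_j^*:i+j=m+1\rangle,\qquad\fb=\langle x_i\wedge x_j:i+j=m,\ j>i+1\rangle, \]
and $\fz$ is spanned by $\zeta=\sum_{i=m-2n}^{2n}(-1)^ix_i\wedge x_{m-i}$, which is zero for even $m$. We have $[\xi^\circ,x_i\wedge x_j]=x_{i+1}\wedge x_j+x_i\wedge x_{j+1}$. It follows that $[\xi^\circ,\zeta]=0$, and that the pairing of $\fa$ with $\fb$ is triangular with diagonal entries $\pm1$. So this is a step from $\fn_{m-1}$ to $\fn_m$.

Consider one of the characters of $\fn_m$ arising in this step, and let $\xi$ represent it. Then $\xi-\xi^\circ$ raises weights by at most $\frac12$. The vector $x_{m-2n}^*$ has weight $2n+\frac12$, so it does not occur in $\xi^jx_1$ for $j<2n$. To reach it in $\xi^{2n}x_1$, exactly one factor must raise the weight by $\frac12$ and the others must act as in \eqref{eq:xi}. Its coefficient is therefore
\[ \sum_{i=m-2n}^{2n}(-1)^i(\xi x_i,x_{m-i})=\tfrac12\tr(\xi\zeta). \]
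By Lemma \ref{lem:cyclic}, the character is negligible unless it vanishes on $\fz$. So Lemma \ref{lem:exchange} applies to every step of the second part.

For the value $c\ne c_0$, the Borel datum is negligible by Lemma \ref{lem:orbG}, and hence so is $(\fm_1,\ell_c)$. This verifies the hypothesis for the step $p=1$. For $c=c_0$, let $g_0$ lift the element of $\SO(V)$ carrying the standard hyperbolic basis to $(x_i,x_i^*)$. It fixes $w_1$ and $w_1^*$, so it lies in the spinor similitude group of their orthogonal complement and commutes with $\tau_a$.
\end{proof}

\begin{defn}
We say that $f\in\Sc$ is \emph{linked} to $f^\sharp\in\Sc$ if there is a sequence from $f$ to $g_0f^\sharp$ in which consecutive terms have the form $\sum_i\hat\alpha_i*f_i$ and $\sum_i\alpha_i*f_i$, for the successive steps of Proposition \ref{prop:chain}. In this case we say that $\sC f^\sharp\in\Sc_H$ and $\sD f\in\Sc_R$ \emph{match}.
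\end{defn}

\begin{prop}\label{prop:transfer}
Every $f_H\in\Sc_H$ matches some $f_R\in\Sc_R$, and conversely. If $f_H$ and $f_R$ match for $d_0$, then $f_H(m_t^{-1}\,\cdot)$ and $f_R(m_t^{-1}\,\cdot)$ match for $d=t^2d_0$.
\end{prop}

\begin{proof}
Applying \cite{DM} to $\fb$, or to $\fa$, we can run through the chain in either direction starting from any function. With Lemma \ref{lem:surj} this gives the first statement.

We have $m_tJ_{d_0}m_t^{-1}=t^{-1}J_d$. So $f\mapsto f^t=f(m_t^{-1}\,\cdot)$ carries the three spaces for $d_0$ to those for $d$. It commutes with right convolution, and hence preserves linking. The determinant of $m_t$ is $t^{-n}$ on $L$, it is $t^{-n(n-1)/2}$ on each of $\fr$ and $\fn_Q^U$, and it is $1$ on $\fn_Q$. Therefore
\[ \sC(f^t)=|t|^{n(n-1)/2}(\sC f)^t,\qquad\sD(f^t)=|t|^{n(n-1)/2}(\sD f)^t, \]
with the same factor in both formulas.
\end{proof}

\subsection{The fundamental lemma}
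Now let $v\notin S$, with residue field of order $q$.

\begin{lem}\label{lem:link}
If $f\in\Sc$ is $\KK$-invariant and $0<|a|\le1$, then $|a|^{n-1}\tau_af$ is linked to $\tau_af$. In particular $f$ is linked to itself.
\end{lem}

\begin{proof}
In each of the $n-1$ steps with $p\le0$, the function $\tau_af$ is fixed by the $\O$-lattices with bases $(a^{-1}a_1,a_2,\dots)$ and $(ab_1,b_2,\dots)$. These are dual to each other because $|a|\le1$. Let $\alpha$ be the characteristic function of the first lattice divided by its volume. Then $\hat\alpha$ is the characteristic function of the second, so $\alpha*\tau_af=\tau_af$ and $\hat\alpha*\tau_af=|a|\tau_af$. In all other steps $\fa$ and $\fb$ commute with $\tau_a$, and we use the standard lattices, of volume one. Finally $g_0\tau_af=\tau_af$.
\end{proof}

The next proof uses an involution in the manner of Gelfand. A similar argument at split places appears in \cite[\S2]{XZ}.

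\begin{lem}\label{lem:lift}
For every $h\in\Hc$ there is a $\KK$-invariant $f_h\in\Sc$ with $\sC f_h=hf_H^0$.
\end{lem}

\begin{proof}
Let $\Sigma\subset\GSp_{2n}(\C)$ be the set of elements with similitude $\omega(\varpi)$. We first show that the action of $h$ on $\Sc_H^K$ depends only on the restriction of its Satake transform $\hat h$ to $\Sigma$.

Let $\iota(g)$ be the inverse of the adjoint of $g$ for the symplectic form $\sum_i e_i^*\wedge w_i^*$ on $L$. The involution $\iota$ preserves $K$ and $H$, and replaces $\det_E$ by the inverse of its conjugate. Hence $f^\iota(g)=\omega(\det g)f(\iota g)$ defines an involution of $\Sc_H^K$. On the subgroup $\prod_i\GL\langle e_i,w_i\rangle$ we have $\iota((g_i))=(g_i/\det g_i)$, so $f^\iota=f$ there. By Lemma \ref{lem:lattice}, $f^\iota=f$ everywhere. It follows that $\hat h(x)$ and $\hat h(\omega(\varpi)x^{-1})$ define the same operator. Also $\det x$ acts as $\omega(\varpi)^n$. Thus each $\tr\Lambda^{2n-j}x-\omega(\varpi)^{n-j}\tr\Lambda^jx$, for $0\le j<n$, acts as zero. These elements generate the ideal of $\Sigma$, which proves the claim.

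For $\KK$-invariant $f$, the function $g\mapsto\int_{N_P^U\bs N_P}f(ug)\,du$ on $\GG$ is left $N_P$-invariant and right $\KK$-invariant. Its restriction to $G$ is $\delta_P^{1/2}|\det|^{-1/2}\sC f$. Consider the Hecke operator of $\GG$ whose Satake transform is the $j$-th power sum in the standard representation of the dual group. By transitivity of the Satake transform, $\sC$ intertwines it with an element of $\Hc$ whose transform on $\Sigma$ is $(q^{j/2}+q^{-j/2})\tr x^j$. These functions generate the restriction of $\Hc$ to $\Sigma$. Since $\sC f^0=f_H^0$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:FL}
With $f_h$ as in Lemma \ref{lem:lift}, we have $[\sD f_h]=[h'f_R^0]$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:orbG}, the complement of the closed $P$-orbit of $J_d$ contains no relevant point for $N_PN$. So $\sC$ identifies the twisted $N_PN$-coinvariants of $\Sc$ with the Whittaker coinvariants of $\Sc_H$ (see \cite[\S6]{BZ}). The map $\sD$ carries the twisted $N_QN'$-coinvariants of $\Sc$ to the Whittaker coinvariants of $\Sc_R$. By Lemma \ref{lem:exchange} and Proposition \ref{prop:chain}, there is thus a linear map $\mathcal T$ with $\mathcal T[\sC f^\sharp]=[\sD f]$ whenever $f$ is linked to $f^\sharp$.

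Let $f$ be $\KK$-invariant. We have $\sC(\tau_af)=|a|^{n-1}\tau_a\sC f$ and $\sD(\tau_af)=\tau_a\sD f$. So Lemma \ref{lem:link} gives $\mathcal T[\tau_a\sC f]=[\tau_a\sD f]$ for $|a|\le1$. In both $G$ and $G'$ we have $\delta_B^{1/2}(\tau_a)=|a|^{n-1/2}$, and $\tau_{\varpi^j}$ corresponds to the $j$-th symmetric power of the standard representation. Let $\mathsf s_j\in\Hc$ have transform $\tr\Sym^jx$. By \eqref{eq:CS},
\begin{equation}\label{eq:sym}
\mathcal T[\mathsf s_j\sC f]=[\mathsf s_j'\sD f]\qquad(j\ge0).
\end{equation}
Taking $j=0$, we see that the proposition is equivalent to $\mathcal T[hf_H^0]=[h'f_R^0]$. This holds for $h=1$ by Lemma \ref{lem:unit}. If it holds for $h$, then \eqref{eq:sym} gives
\[ \mathcal T[\mathsf s_jhf_H^0]=[\mathsf s_j'\sD f_h]=[\mathsf s_j'h'f_R^0]. \]
For the last equality, note that $\mathsf s_j'$ is induced by an element of the Bernstein center of $G'$, which acts on the coinvariants. The algebra $\Hc$ is generated by the $\mathsf s_j$ and the operator with transform $(\det x)^{-1}$. The latter acts by $\omega(\varpi)^{-n}$ on both sides.
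\end{proof}

\section{A relative trace identity}\label{sec:rti}

We return to the number field $F$, and fix $(d,\chi)$ satisfying (b). Let $f_{H,S}$ and $f_{R,S}$ match over $F_S$. Extend them by $f_H^0$ and $f_R^0$ outside $S$, and let $\theta$ and $\theta'$ be the resulting theta series on $G(\A)$ and $G'(\A)$. Let $\Hc^S$ be the spherical Hecke algebra of $G$ outside $S$.

\begin{prop}\label{prop:geom}
For all $h\in\Hc^S$ we have $\Wh(h\theta)=\Wh'(h'\theta')$.
\end{prop}

\begin{proof}
In a Fourier coefficient of $\theta_f$, only relevant points of $X(F)$ contribute. Unfolding with Lemmas \ref{lem:orbG} and \ref{lem:orbG'}, we find that the coefficient of $\theta_f$ along $N_PN$ is $\Wh(\theta_{\sC f})$, and the one along $N_QN'$ is $\Wh'(\theta_{\sD f})$.

We may assume $h=\otimes h_v$. Choose $f_S$ linked to $f_S^\sharp$ with $\sD f_S=f_{R,S}$ and $\sC f_S^\sharp=f_{H,S}$. For $v\notin S$ take $f_v=f_v^\sharp=f_{h_v}$, which is $f^0$ for almost all $v$. This function is linked to itself by Lemma \ref{lem:link}. Lemma \ref{lem:exchange} and Proposition \ref{prop:chain} now give $\Wh(\theta_{\sC f^\sharp})=\Wh'(\theta_{\sD f})$. The left side is $\Wh(h\theta)$. The right side depends on $\sD f_v$ only through $[\sD f_v]$, so it equals $\Wh'(h'\theta')$ by Proposition \ref{prop:FL}.
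\end{proof}

Let $\pi$ be cuspidal, with central character $\omega^n$, and unramified outside $S$. Let $\theta_\pi\in\pi$ be the form with the same inner products against $\pi$ as $\theta$. It is a smooth vector because $\theta$ has uniform moderate growth. Define $\theta_\sigma'\in\sigma$ in the same way. For ideals $\fq$ prime to $S$, define $h_\fq\in\Hc^S$ by the formal identity
\[ \sum_\fq\hat h_\fq(\Pi)\,N\fq^{-s}=L^S(s,\Pi\times\bar\pi). \]
By Proposition \ref{prop:geom}, we may put, for large $\operatorname{Re}s$,
\[ \mathcal Z(s)=\sum_\fq\Wh(h_\fq\theta)\,N\fq^{-s}=\sum_\fq\Wh'(h_\fq'\theta')\,N\fq^{-s}. \]
We compute its residue at $s=1$ from each side. For the standard properties of Rankin--Selberg $L$-functions, see \cite{Cog}.

\begin{lem}\label{lem:specG}
The series $\mathcal Z(s)$ continues meromorphically to $\C$, and
\[ \Res_{s=1}\mathcal Z(s)=\Wh(\theta_\pi)\Res_{s=1}L^S(s,\pi\times\bar\pi). \]
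\end{lem}

\begin{proof}
By \cite{DM} and linearity, we may assume $\theta=\alpha*\theta_1$, where $\alpha\in C_c^\infty(G(F_S))$ and $\theta_1$ is a $K^S$-fixed theta series. Then
\[ \Wh(h\theta)=\int_{N(F_S)\bs G(F_S)}\eta(g)\,\Wh(gh\theta_1)\,dg, \]
where $\eta$ is smooth, $\psi^{-1}$-equivariant and compactly supported modulo $N(F_S)$.

Let $\mathbf e=(0,\dots,0,1)$, and let $P_1$ be its stabilizer. The Kirillov model of $\bar\pi_S$ contains $C_c^\infty(N\bs P_1,\psi^{-1})$, by \cite{BZ} at finite places and \cite{Ja,Ke} at infinite places. The inclusion is continuous by the closed graph theorem. Apply this to the functions $p\mapsto\eta(pg)|\det pg|^{-s}$. We obtain a smooth compactly supported function $\Phi_s$ on $F_S^{2n}$, with values in $\bar\pi^{K^S}$ and holomorphic in $s$, such that the Whittaker function of $\Phi_s(\mathbf eg)$ has the value $\eta(g)|\det g|^{-s}$ at $g$. Extend $\Phi_s$ to $\A^{2n}$ by the characteristic functions of the $\O_v^{2n}$. For large $\operatorname{Re}s$ we claim that
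\[ \mathcal Z(s)=\int_{G(F)\bs G(\A)}\theta_1(g)\sum_{0\ne x\in F^{2n}}\Phi_s(xg)(g)\,|\det g|^s\,dg . \]
Indeed, the Fourier expansion of the cusp form $\Phi_s(\mathbf eg)$ unfolds the right side to an integral over $N(\A)\bs G(\A)$. The places in $S$ give the integral against $\eta$. The other places give $\sum h_\fq N\fq^{-s}$, by \eqref{eq:CS} and the Cauchy identity.

Cusp forms decrease rapidly and $\theta_1$ has moderate growth. So Poisson summation in $x$ continues the integral, as in the usual Rankin--Selberg theory. The residue at $s=1$ is a constant times the integral of $\theta_1$ against the cusp form $\int_{\A^{2n}}\Phi_1(x)\,dx\in\bar\pi$. It is therefore unchanged when $\theta_1$ is replaced by its projection to $\pi$. That replacement turns $\theta$ into $\theta_\pi$, and turns $\mathcal Z(s)$ into $L^S(s,\pi\times\bar\pi)\Wh(\theta_\pi)$.
\end{proof}

\begin{lem}\label{lem:specG'}
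The function $\mathcal Z(s)-L^S(s,\pi\times\bar\pi)\Wh'(\theta_\sigma')$ is entire.
\end{lem}

\begin{proof}
By \cite{DM}, $\Wh'(h'\theta')$ is a finite sum of inner products $\langle h'\theta_1',\Xi\rangle$. Here $\theta_1'$ is a theta series, square integrable modulo the center with all its derivatives, and $\Xi$ is a Whittaker Poincar\'e series with compact support modulo the center. The spectral decomposition \cite{MW} gives
\[ \Wh'(h'\theta')=\int\hat h'(\rho)\,d\mu(\rho) \]
for a finite complex measure $\mu$ on the automorphic representations $\rho$ of some fixed level which occur in $L^2$. Let $\|\rho\|$ be one plus the norm of the infinitesimal character. Applying the center of the enveloping algebra to $\theta_1'$ shows that every power of $\|\rho\|$ is $|\mu|$-integrable.

Each $\rho$ is realized by values or residues of Eisenstein series attached to a cuspidal representation $\rho_1\otimes\dots\otimes\rho_r\otimes\rho_0$ of a Levi subgroup $\prod\GL_{n_i}\times\GSpin_{2n_0+1}$, with bounded real exponents. If $\rho_0$ is not generic, these series have zero Whittaker coefficient and are orthogonal to $\Xi$. So $\mu$ is carried by the $\rho$ with $\rho_0$ generic.

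By \cite{AS1}, a generic cuspidal $\rho_0$ has an automorphic transfer to $\GL_{2n_0}$, compatible with it at the archimedean places and outside $S$. Hence the Satake parameters of $\rho$ outside $S$ are those of an isobaric representation $\Pi$ of $G(\A)$ with central character $\omega^n$, and $\Pi$ is not cuspidal if $r>0$. The function $L^S(s,\Pi\times\bar\pi)$ is entire, and of finite order in vertical strips, unless $\Pi$ is a twist of $\pi$ by a power of $|\det|$. In that case the central characters force $\Pi\cong\pi$, and $\rho$ is cuspidal. These $\rho$ contribute $L^S(s,\pi\times\bar\pi)\Wh'(\theta_\sigma')$ to $\mathcal Z(s)$.

For the other $\rho$ it remains to bound the $L$-function by a power of $\|\rho\|$, locally uniformly in $s$. We use the functional equation \cite{Sha}
\[ L^S(s,\Pi\times\bar\pi)=\prod_{v\in S}\gamma_v(s)\cdot L^S(1-s,\Pi^\vee\times\pi), \]
where $\gamma_v$ is the product of the Langlands--Shahidi factors attached to the $\rho_{i,v}$ and $\bar\pi_v$. Take $M$ large, independently of $\rho$. The Euler products are uniformly bounded where their argument has real part at least $M$. Consider the line $\operatorname{Re}s=1-M$. For finite $v$, multiplicativity shows that $\gamma_v$ depends only on the supercuspidal support of $\rho_v$. This ranges over a compact set, since $\rho_v$ is unitary of fixed level, so $\gamma_v$ is uniformly bounded on the line. For infinite $v$, Stirling's formula bounds $\gamma_v$ by a fixed power of $\|\rho\|+|s|$. The Phragm\'en--Lindel\"of principle gives a bound of the same kind for $L^S(s,\Pi\times\bar\pi)$ in $1-M\le\operatorname{Re}s\le M$. So the integral over these $\rho$ is entire.
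\end{proof}

Since $L^S(s,\pi\times\bar\pi)$ has a simple pole at $s=1$, the two lemmas give the following.

\begin{prop}\label{prop:spec}
We have $\Wh(\theta_\pi)=\Wh'(\theta_\sigma')$.\qed
\end{prop}

\section{Main results}

\subsection{Bessel periods}
For a Schwartz function $\alpha$ on $G(F_S)$ put
\[ \phi_\alpha=\sum_\phi\overline{\Wh(\phi)}\,\pi(\alpha)\phi, \]
where $\phi$ runs over an orthonormal basis of $\pi^{K^S}$. This is the smooth vector obtained by applying $\pi(\alpha)$ to the Whittaker distribution vector. For a Schwartz function $\alpha'$ on $G'(F_S)$, define $\phi_{\alpha'}'\in\sigma^{K'^S}$ in the same way. We say that $\alpha$ and $\alpha'$ \emph{match} if the functions
\[ f_H(g)=\int_{H_{d_0}(F_S)}\overline{\alpha(hg)}\,\chi_0({\det}_Eh)^{-1}dh,\qquad
f_R(g)=\int_{R_{d_0}(F_S)}\overline{\alpha'(rg)}\,\nu(r)^{-1}dr \]
match for $(d_0,\chi_0)$. By Proposition \ref{prop:transfer}, every $\alpha$ matches some $\alpha'$, and conversely.

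\begin{thm}\label{thm:test}
Let $\alpha$ and $\alpha'$ match. Then for every cuspidal $\pi$ with central character $\omega^n$ which is unramified outside $S$, and for every admissible $(d,\chi,t)$,
\[ \Pc_{d,\chi}\big(\pi(m_t)\phi_\alpha\big)=\Bc_{d,\chi}\big(\sigma(m_t)\phi_{\alpha'}'\big). \]
\end{thm}

\begin{proof}
By Proposition \ref{prop:transfer}, $f_H(m_t^{-1}\,\cdot)$ and $f_R(m_t^{-1}\,\cdot)$ match for $(d,\chi)$. Let $\theta$ and $\theta'$ be the associated theta series. By our choice of measures, $f_H(m_t^{-1}\,\cdot)$ is the average over $H_d(F_S)$ of $\overline{\alpha(m_t^{-1}\,\cdot)}$, and $f_H^0$ is the average of the characteristic function of $K_v$. Unfolding gives
\[ \langle\phi,\theta\rangle=\Pc_{d,\chi}\big(\pi(m_t)\pi(\alpha)\phi\big)\qquad(\phi\in\pi^{K^S}). \]
Hence
\[ \overline{\Wh(\theta_\pi)}=\sum_\phi\langle\phi,\theta\rangle\overline{\Wh(\phi)}=\Pc_{d,\chi}\big(\pi(m_t)\phi_\alpha\big). \]
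In the same way $\overline{\Wh'(\theta_\sigma')}=\Bc_{d,\chi}(\sigma(m_t)\phi_{\alpha'}')$. Now apply Proposition \ref{prop:spec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is enough to show that the $\phi_\alpha$ exhaust $\pi^{K^S}$ and the $\phi_{\alpha'}'$ exhaust $\sigma^{K'^S}$. The smooth vectors of an irreducible unitary representation form a simple module over the Schwartz algebra (see \cite{BK} for the archimedean places). The $\phi_\alpha$ form a nonzero submodule of $\pi^{K^S}$, so they fill it.

By uniqueness of Whittaker functionals, $\sigma$ is multiplicity free. Its constituents with $K'^S$-fixed vectors have the same components outside $S$, by \cite{AS1} and strong multiplicity one for $G$. Only finitely many have a given level, since $\pi$ determines their infinitesimal character. So $\sigma^{K'^S}$ is a direct sum of pairwise nonisomorphic simple modules. The $\phi_{\alpha'}'$ form a submodule with nonzero projection to each summand, and hence fill the sum.
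\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonvan}]
Given $(d,\chi)$ and a form in $\pi$ or $\sigma$, take $S$ so large that the form is spherical, $d$ is a unit, and $\pi$ and $\chi$ are unramified outside $S$. Then $(d,\chi,1)$ is admissible for $(d_0,\chi_0)=(d,\chi_S)$. By Theorem \ref{thm:main}, $\Pc_{d,\chi}$ is nonzero on $\pi$ exactly when $\Bc_{d,\chi}$ is nonzero on $\sigma$. In that case $\sigma\ne0$, which gives the pole.

For $\omega=1$ we apply \cite[Theorem 5.7]{JZ}. It states that a nonzero Bessel period of cuspidal representations of special orthogonal groups with generic parameters implies the nonvanishing of the central value of their tensor product $L$-function. For $\SO_{2n+1}\times\SO_2$ that value is $L(1/2,\pi_E\otimes\chi^{-1})$.
\end{proof}

\subsection{The Shintani lifting}\label{sec:shintani}
Let $\omega=1$ and $\chi=1$. We use the Weil representation of $\Mp_{2n}\times\SO(W)$ on Schwartz functions of $\mathbf x=(x_1,\dots,x_n)\in W^n$. A symmetric matrix $b$ in the Siegel unipotent radical acts by multiplication by $\psi(\frac12\sum b_{ij}(x_i,x_j))$. An element $u$ of the upper unitriangular group $N_n\subset\GL_n$ sends $\Phi(\mathbf x)$ to $\Phi(\mathbf xu)$. The root of unity $\epsilon(t)$ is defined by
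\[ (\tilde m_t\Phi)(\mathbf x)=\epsilon(t)\,|t|_S^{-n(2n+1)/2}\,\Phi(t^{-1}\mathbf x). \]
We put
\[ \Wh_d(\tilde\phi)=\int_{[N_n]}\int_{[\Sym_n]}\tilde\phi(bu)\,\psi\Big(d\,b_{nn}+\sum_iu_{i,i+1}\Big)\,db\,du. \]

\begin{proof}[Proof of Theorem \ref{thm:shintani}]
We begin with a computation of Furusawa \cite{Fu}. Apply $\Wh_d$ to the theta kernel attached to $\Phi$. The integral over $b$ selects the $\mathbf x\in W^n(F)$ with Gram matrix $\mathrm{diag}(0,\dots,0,-2d)$. If some $x_j$ with $j<n$ is a combination of the preceding vectors, then the character is nontrivial on the stabilizer of $\mathbf x$ in $N_n$, and $\mathbf x$ does not contribute. By Witt's theorem the remaining $\mathbf x$ form the $G'(F)$-orbit of $\mathbf y=(y_1,\dots,y_n)$. So the result is the theta series, over $R(F)\bs G'(F)$, of the $\nu^{-1}$-equivariant function
\[ f_\Phi(g)=\int_{N_n(\A)}\Phi(g^{-1}\mathbf yu)\,\psi\Big(\sum_iu_{i,i+1}\Big)\,du . \]

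For $v\notin S$ let $\Phi_v$ be the characteristic function of $W(\O_v)^n$. Since $\ord_vd\in\{0,1\}$, condition (b) holds. The support argument for $\sD f^0$ in Lemma \ref{lem:unit} used only equivariance and the integrality of the vectors in \eqref{eq:Jeps}, so it applies to $f_{\Phi_v}$. Also $\mathbf yu$ is integral exactly when $u$ is. Hence $f_{\Phi_v}=\overline{f_R^0}$.

Fix $d_0\in\Delta$, and let $\phi'$ be the form given by Theorem \ref{thm:main}. By \cite{DM}, $\phi'=\sum_i\sigma(\alpha_i)\phi_i'$ with $\alpha_i\in C_c^\infty(G'(F_S))$ and $\phi_i'\in\sigma^{K'^S}$. The orbit of $\mathbf y_{d_0}$ is locally closed in $W^n(F_S)$, and it is a principal $N_n$-bundle over $R_{d_0}\bs G'$. So there are $\Phi_i\in C_c^\infty(W^n(F_S))$ with
\[ f_{\Phi_i}(g)=\int_{R_{d_0}(F_S)}\alpha_i(rg)\,\nu(r)\,dr. \]
We may assume that $\Phi_i$ vanishes wherever $-\frac12(x_n,x_n)\in\Delta\setminus\{d_0\}$. Let $\tilde\phi_{d_0}$ be the sum over $i$ of the theta lifts of $\phi_i'$ with respect to $\Phi_i\otimes\bigotimes_{v\notin S}\Phi_v$.

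If $d=t^2d_0$, then $t^{-1}\mathbf y_d=m_t\mathbf y_{d_0}$. Unfolding as in the proof of Theorem \ref{thm:test} gives
\[ \Wh_d(\tilde m_t\tilde\phi_{d_0})=\epsilon(t)\,|t|_S^{-n(2n+1)/2}\,\Bc_{d,1}\big(\sigma(m_t)\phi'\big). \]
If instead $d=t^2d_1$ with $d_1\in\Delta\setminus\{d_0\}$, the left side is zero by the choice of the $\Phi_i$. By \eqref{eq:main}, the form $\tilde\phi=\sum_{d_0\in\Delta}\tilde\phi_{d_0}$ has the required coefficients.
\end{proof}

\end{document}
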